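\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}\ }

\title[H\"older stability without BV]{Entropy solutions of $2\times2$ conservation laws are H\"older-stable in $L^2$ in the small-$L^\infty$ setting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a strictly hyperbolic, genuinely nonlinear system of two conservation laws on the line, we prove that any two entropy solutions $u,v$ of small amplitude satisfy, locally in space,
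\[
\|u(\cdot,t)-v(\cdot,t)\|_{L^2}\le K\sqrt{\|u(\cdot,0)-v(\cdot,0)\|_{L^2}}.
\]
The exponent is optimal. Chen, Faile and Krupa obtained this estimate for $v$ of small total variation and $u$ with strong traces. Here no bound on the variation, no trace property and no regularity of the data is assumed for either solution. In particular, the Glimm--Lax solution is unique for \emph{every} datum that is small in $L^\infty$. We also prove that every entropy solution of small amplitude has locally bounded variation at all positive times.
\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{system}
\partial_tu+\partial_xf(u)=0,\quad x\in\R,\ 0<t<T,\qquad u(\cdot,0)=u^0,
\end{equation}
for an unknown $u=(u_1,u_2)$ close to a fixed state $d\in\R^2$.

\begin{assumption}\label{assum}
The flux $f$ is $C^\infty$ near $d$. The matrix $f'(d)$ has real eigenvalues $\lambda_1<\lambda_2$, and both families are genuinely nonlinear at $d$.
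\end{assumption}

Fix a ball $\mathcal V$ centered at $d$, small in terms of $f$. An \emph{entropy solution} is a weak solution of \eqref{system} with values in $\mathcal V$ such that
\[
\partial_t\eta(u)+\partial_xq(u)\le0\quad\text{in }\mathcal D'(\R\times(0,T))
\]
whenever $\eta,q\in C^2(\mathcal V)$, $q'=\eta'f'$ and $\eta$ is convex. We always use the representative that is weakly continuous in time, and we set
\[
\mathcal S_\e:=\{u\text{ entropy solution}:\ \|u-d\|_{L^\infty}\le\e\}.
\]
By the theorem of Glimm and Lax \cite{GL}, in the form given by Bianchini, Colombo and Monti \cite{BCM}, every $u^0$ with $\|u^0-d\|_{L^\infty}$ small has a global entropy solution with $\|u-d\|_{L^\infty}\le C\|u^0-d\|_{L^\infty}^{1/2}$. The total variation of $u^0$ may be infinite.

Chen, Faile and Krupa \cite{CFK} proved H\"older-$\frac12$ stability in $L^2$ for solutions of small total variation, among bounded solutions with the Strong Trace Property. The question we address is the following.

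\medskip
\noindent\fbox{\parbox{0.97\textwidth}{(Problem $\e$-$L^\infty$) Does the same estimate hold for every pair of solutions in $\mathcal S_\e$, with no BV or trace hypothesis on either of them?}}
\medskip

\begin{theorem}[Main theorem: $L^2$-H\"older stability without BV]\label{main}
Let Assumption \ref{assum} hold and fix $\theta\in[\frac13,1)$. There are $\e,K,s>0$ such that, for all $u,v\in\mathcal S_\e$, $R>0$ and $t\in[0,T)$,
\begin{align}
\|u(\cdot,t)-v(\cdot,t)\|_{L^2(-R,R)}&\le K(R+t)^{1/4}\sqrt{\|u^0-v^0\|_{L^2(-R-st,R+st)}},\label{mainL2}\\
\|u(\cdot,t)-v(\cdot,t)\|_{L^1(-R,R)}&\le K(R+t)^{1-\theta}\,\|u^0-v^0\|^\theta_{L^1(-R-st,R+st)}.\label{mainL1}
\end{align}
\end{theorem}

The first half of the proof is a regularity theorem.

\begin{theorem}[Regularization]\label{reg}
Let Assumption \ref{assum} hold. There is $K>0$ such that, for $\e$ small, every $u\in\mathcal S_\e$ satisfies
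\[
\TV(u(\cdot,t);J)\le K\big(|J|/t+\sqrt\e\big)\qquad\text{for all }t\in(0,T)\text{ and all intervals }J.
\]
\end{theorem}

Three comments on these statements are in order.
\begin{itemize}
\item The constants do not depend on any norm of the data. Estimate \eqref{mainL2} is that of \cite[Theorem 1]{CFK}, without the BV bound on $v$, the Strong Trace Property of $u$, or the convexity condition \cite[Assumption 1(d)]{CFK}.
\item The exponent in \eqref{mainL2} cannot be raised, by the example in \cite[Section 1.2]{CFK}. Changing the strength of a shock by $\delta$ from one side moves it by about $\delta$ in unit time, which costs $\sqrt\delta$ in $L^2$.
\item Theorem \ref{main} does not contain all of \cite[Theorem 1]{CFK}. There $u$ may have large amplitude and needs only one entropy inequality, the flux is $C^4$, and large-BV isothermal flows are included. We do not prove \eqref{mainL2} for $u$ of large amplitude, and we do not decide whether \eqref{mainL1} holds with $\theta=1$.
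\end{itemize}

\subsection{Uniqueness for arbitrary small $L^\infty$ data}

The existence theorem quoted above and Theorem \ref{main} give at once:

\begin{corollary}\label{cor}
There are $\e,\e_1>0$ such that every $u^0$ with $\|u^0-d\|_{L^\infty}\le\e_1$ has exactly one solution in $\mathcal S_\e$. It is the Glimm--Lax solution.
\end{corollary}

Bressan, Marconi and Vaidya \cite{BMV} proved uniqueness, and an estimate of the form \eqref{mainL1}, for Glimm--Lax solutions that attain their data at an algebraic rate. The strongest result we know is due to Cheng, Faile and Krupa \cite{ChFK}. It covers data in a fractional Sobolev space, with $\e_1$ depending on the Sobolev exponent and $K$ on the Sobolev norms, within the class of solutions already known to obey a bound like that of Theorem \ref{reg}. Uniqueness for general bounded data is their Open Problem~1. Corollary \ref{cor} solves it for smooth fluxes, in a class with no a priori decay.

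\subsection{Idea of the proof and comparison with previous works}

In \cite{BMV,ChFK} the $L^1$ Lipschitz constant from time $t$ to time $1$ is bounded by a negative power of $t$. This loss is offset by a rate of convergence to the data, which a general bounded datum does not provide. The \emph{primitive} of a solution, however, always converges at the rate $O(t)$, and we exploit this. There are three ingredients.

\begin{itemize}
\item \textbf{An $L^2$ estimate whose constant ignores the total variation.} We use $a$-contraction with shifts \cite{LV,KV,GKV} and shifted front tracking \cite{CKV,CFK}, with weights on rarefactions as in \cite{ChFK}. After a Lagrangian change of variables \cite{Wa}, the weight can be kept between two universal constants even when the variation is large. Together with a fractional regularity estimate in the style of Golse and Perthame \cite{GP}, this gives Theorem \ref{reg}.

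\item \textbf{Shifts without the Strong Trace Property.} Krupa \cite{Kr} showed that this property cannot be dropped for a certain $p$-system with one entropy that is not genuinely nonlinear. Using all entropies, Talamini \cite{Ta} obtained traces in a weaker, averaged sense. We construct shifts from blow-ups alone. The two Liouville theorems involved are small-amplitude cases of results in \cite{AMT,Ta}. We include short proofs, which, as in \cite{Ta}, use potentials of entropies of Perthame--Tzavaras type \cite{PT}.

\item \textbf{Interpolation for primitives.} We prove an $L^1$ estimate, adapting \cite{BLY,HL}, and a maximum principle for primitives. In the latter each component is driven only by the other one. Nonlinear interpolation, in the spirit of Tartar \cite{Tar}, then shows that a weak $p$-variation norm of the primitive of $u-v$ at most doubles while the time is multiplied by any fixed large factor. A recursion across scales gives Theorem \ref{main}.
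\end{itemize}

\subsection{Plan for the paper}
Section \ref{sec:prelim} puts the system in normal form. Section \ref{sec:diss} contains the dissipation and fractional regularity estimates, and Section \ref{sec:ft} the front tracking scheme. In Section \ref{sec:weight} we build the weight and prove Theorem \ref{reg}. Theorem \ref{main} is proved in Section \ref{sec:main}. The construction of the shifts is postponed to Section \ref{sec:shift}.

\subsection{Notation}
\begin{itemize}
\item If $i\in\{1,2\}$ is one family, $j=3-i$ is the other. We write $u(t)=u(\cdot,t)$ and $x_\pm=\max(\pm x,0)$.
\item $[g]=g^+-g^-$ is a jump from left to right. For a curve $x=h(t)$, $\delta_h$ is the measure $\varphi\mapsto\int\varphi(h(t),t)\,dt$.
\item Unless stated otherwise, $C$, $c$ and implied constants depend only on $f$ and $\theta$. A constant $C_N$ may also depend on $N$. We write $A\sim B$ for $cB\le A\le CB$.
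\end{itemize}

\section{Assumptions and preliminaries}\label{sec:prelim}

\subsection{Normal form}\label{sec:normal}
An affine change of unknown, a Galilean change of frame and a change of time unit affect only the constants in our theorems. So we assume $d=0$, $f(0)=0$, $f'(0)=\operatorname{diag}(-1,1)$ and $\partial_i^2f_i(0)=1$.

A \emph{primitive} of a solution $u$ is a Lipschitz function $U$ with $U_x=u$ and $U_t=-f(u)$. Given $\mathbf k\in\R^2$, put $y=x+\mathbf k\cdot U(x,t)$. For small $u$ this change of variables is bi-Lipschitz. The function $\tilde U(y,t)=U(x,t)$ is a primitive of $\tilde u$ for the flux $\tilde f$, where
\[
\tilde u=\frac u{1+\mathbf k\cdot u},\qquad\tilde f(\tilde u)=f(u)-(\mathbf k\cdot f(u))\,\tilde u.
\]
Entropy pairs correspond through $\eta\,dx-q\,dt=\tilde\eta\,dy-\tilde q\,dt$. Thus $\eta(u)=(1+\mathbf k\cdot u)\tilde\eta(\tilde u)$, which is convex exactly when $\tilde\eta$ is. Entropy solutions are therefore mapped to entropy solutions, as in \cite{Wa}.

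Up to cubic terms, $\tilde f(\tilde u)=f(\tilde u)+2\tilde u_1\tilde u_2(-k_2,k_1)$. We choose $\mathbf k$ to cancel the mixed terms. Dropping the tildes,
\begin{equation}\label{normal}
f_i(u)=(-1)^iu_i+\tfrac12u_i^2+\tfrac{\beta_i}2u_j^2+O(|u|^3).
\end{equation}
Theorem \ref{reg} is invariant under this transformation. \emph{We assume \eqref{normal} everywhere except in Section \ref{sec:final}.} The reflection $x\mapsto-x$, $(u_1,u_2)\mapsto(-u_2,-u_1)$ preserves the form \eqref{normal} and exchanges the families, so we often treat only $i=1$.

\subsection{Fronts}
Let $w=u+O(|u|^2)$ be Riemann coordinates, with $w_j$ constant along $i$-rarefaction curves. Then $\lambda_i=(-1)^i+w_i+O(|w|^2)$. Let $Q_r=\{|w_1|,|w_2|\le r\}$. The total variation of a state-valued function means $\TV(w_1)+\TV(w_2)$. Renaming $\e$, we assume that entropy solutions take values in $Q_\e$.

Let $\lambda_k(u,v)$ and $r_k(u,v)$ be the eigenvalues and eigenvectors of $\int_0^1f'(v+\xi(u-v))\,d\xi$, where the $k$-th component of $r_k$ is $1$. Up to smooth terms of second order,
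\begin{equation}\label{eig}
\lambda_i(u,v)=(-1)^i+\tfrac12(u_i+v_i),\qquad r_j(u,v)\cdot e_i=(-1)^j\tfrac{\beta_i}4(u_j+v_j).
\end{equation}
Along the $i$-th Hugoniot curve from the left state $w$, a jump $\sigma$ in $w_i$ comes with a jump
\begin{equation}\label{hug}
\phi_i(w,\sigma)=\sigma^3\hat\phi_i(w,\sigma)
\end{equation}
in $w_j$, with $\hat\phi_i$ smooth. The entropy production of such a discontinuity is of third order in $\sigma$, and the admissible ones have $\sigma<0$; see \cite[Chapter 8]{Da}.

Let $0<\nu\le\e^3$. An \emph{$i$-front} is a pair of states $u_L,u_R\in Q_{2\e}$ whose jumps $\sigma=[w_i]$ and $\tau=[w_j]$ satisfy $|\tau-\phi_i(w(u_L),\sigma)|\le C\nu^{2/3}|\sigma|$, and either $\sigma<0$ (a \emph{shock}) or $\sigma=\nu$ (a \emph{rarefaction}). Its \emph{strength} is $|\sigma|$ and its \emph{nominal speed} is $s_*=\lambda_i(u_L,u_R)$. Then
\begin{equation}\label{RH}
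[u]=\sigma(e_i+O(\e)),\qquad[f(u)]-s_*[u]=O(\nu^{2/3}|\sigma|).
\end{equation}

\subsection{Entropies}
In Riemann coordinates the entropies solve a linear equation $\partial_1\partial_2\rho=A_1\partial_1\rho+A_2\partial_2\rho$ with smooth coefficients, and Goursat problems for it have smooth solutions. From now on $\eta$ is the entropy equal to $|w|^2/2$ on the axes. Then $\nabla_u^2\eta(0)=I$. We fix a small $r$ such that $\eta$ is uniformly convex on $Q_r$, and take $\mathcal V$ so small that its image lies in $Q_r$.

For an entropy solution $u$ let $\mu=-\partial_t\eta(u)-\partial_xq(u)\ge0$. If $\rho$ is a $C^2$ entropy, then $C\|\rho\|_{C^2}\eta\pm\rho$ is convex. So the production of $\rho$ is a measure bounded by $C\|\rho\|_{C^2}\mu$. The relative quantities
\[
\eta(u|k)=\eta(u)-\eta(k)-\nabla\eta(k)\cdot(u-k),\qquad q(u;k)=q(u)-q(k)-\nabla\eta(k)\cdot(f(u)-f(k))
\]
have production $-\mu$ for each constant $k$. For states of size $O(\e)$ they satisfy $\eta(u|k)\sim|u-k|^2$ and $|q(u;k)|\le2\eta(u|k)$.

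\begin{lemma}\label{lem:cut}
For each family $i$ and each $|k|\le\e$ there are entropy pairs $(\rho_k^\pm,F_k^\pm)$, bounded in $C^2(Q_r)$ uniformly in $k$, which vanish where $\pm(w_i-k)\le0$ and elsewhere satisfy
\[
\rho_k^\pm\sim|w_i-k|^3,\qquad\pm\big(F_k^\pm/\rho_k^\pm-\lambda_i|_{w_i=k}\big)\sim|w_i-k|.
\]
\end{lemma}
\begin{proof}
Take $i=1$. Let $\rho$ be the entropy equal to $(w_1-k)^3$ on $\{w_2=0\}$ and to $0$ on $\{w_1=k\}$. Integrate the equation in $w_2$ for $\partial_1\rho$ and in $w_1$ for $\partial_2\rho$. The resulting integral system is a contraction, with constant $O(r)$, in the norm $\sup|\cdot|/(w_1-k)^2$. Hence $\partial_1\rho=3(w_1-k)^2(1+O(r))$, and $\rho$ vanishes to third order on $\{w_1=k\}$. Its flux is $F=\int_k^{w_1}\lambda_1\partial_1\rho\,dw_1$. Since $\partial_1\lambda_1\sim1$, the pairs $\pm(\rho,F)\mathbf 1_{\{\pm(w_1-k)>0\}}$ have the stated properties.
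\end{proof}

\section{Quantitative dissipation estimates}\label{sec:diss}

\subsection{Shift functions}
Given an $i$-front, let $a_L,a_R>0$ satisfy
\begin{equation}\label{ratio}
\log(a_R/a_L)=\tfrac12(-1)^{i+1}\big(\beta_i\sigma-\sqrt\e\,|\sigma|\big).
\end{equation}
For a curve $h$, let $(\eta^h,q^h)$ equal $a_L(\eta(u|u_L),q(u;u_L))$ where $x<h(t)$, and $a_R(\eta(u|u_R),q(u;u_R))$ where $x>h(t)$.

\begin{proposition}[Existence of shifts without traces]\label{prop:shift}
Let $\e$ be small, $u$ an entropy solution, $x_0\in\R$ and $0<t_0<t_1<T$. For every $i$-front there is a Lipschitz curve $h$ on $[t_0,t_1]$, with $h(t_0)=x_0$ and $|\dot h-(-1)^i|\le C\e$, such that
\[
\partial_t\eta^h+\partial_xq^h\le a_L|\sigma|\big(C\nu^{2/3}-c\sqrt\e\,|\dot h-s_*|^2\big)\delta_h\quad\text{in }\mathcal D'(\R\times(t_0,t_1)).
\]
For a rarefaction one can take $\dot h=s_*$.
\end{proposition}

The proof is in Section \ref{sec:shift}. It uses only Section \ref{sec:prelim} and the next lemma.

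\subsection{Fractional regularity}
Let $B_R$ denote concentric space-time squares of half-side $R$. Write $w=w(u)$ and $\Delta_hw=w(x+h,t)-w(x,t)$.

\begin{lemma}\label{lem:besov}
If $\e$ is small, $u$ is an entropy solution on $B_{4R}$ and $|h|\le R$, then
\[
\iint_{B_R}|\Delta_hw|^8\le\frac CR\int_{-|h|}^{|h|}\iint_{B_{2R}}|\Delta_yw|^7\,dy+C|h|\,\mu(B_{3R})\le CR|h|.
\]
Consequently, the entropy solutions on an open set form a compact subset of $L^1_{\rm loc}$.
\end{lemma}
\begin{proof}
Let $(\rho,F)=(\rho_k^\pm,F_k^\pm)(u)$ and $(\bar\rho,\bar F)=(\rho_k^\mp,F_k^\mp)(u)$, with productions $m$ and $\bar m$. Put $\Pi=\int_x^{x+h}\bar\rho$. The two pairs have disjoint supports, so $F\bar\rho-\rho\bar F=0$. Therefore
\[
\partial_t(\rho\Pi)+\partial_x(F\Pi)=F\bar\rho(\cdot+h)-\rho\bar F(\cdot+h)+m\Pi+\rho\int_x^{x+h}\bar m.
\]
This identity is justified by mollifying the four functions. Test it with a cutoff $\varphi$ between $B_R$ and $B_{2R}$. The last two terms contribute at most $C|h|\mu(B_{3R})$.

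Now integrate over $|k|\le\e$. By Lemma \ref{lem:cut}, $\int(\rho+|F|)|\Pi|\,dk\le C\int_{-|h|}^{|h|}|\Delta_yw|^7dy$. Since $|\partial_j\lambda_i|\le C\e$ on $Q_\e$, the same lemma gives
\[
\pm\int\big(F\bar\rho(\cdot+h)-\rho\bar F(\cdot+h)\big)\,dk\ge c\,(\mp\Delta_hw_i)_+^8-C\e|\Delta_hw|^8.
\]
Add these inequalities over both signs and both families, and absorb the last term. This proves the first bound. The second follows from $\mu(B_{3R})\le CR$, obtained by testing the definition of $\mu$ with a cutoff. Compactness follows because $\partial_tu$ is bounded in $W^{-1,\infty}$.
\end{proof}

\section{The front tracking algorithm}\label{sec:ft}

In this section $N\ge1$ is fixed, $\e$ is small in terms of $N$, and time runs over an interval of length at most $1$. In the proofs $C$ stands for $C_N$. All results remain true when $\e$ is replaced by a fixed multiple. The schemes in the literature, such as \cite{BC}, are set up for small variation, so we give a variant suited to variation of size $N$.

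\subsection{Approximate solutions}
A \emph{configuration} is a finite ordered list of fronts with nondecreasing positions $x_\alpha$, whose states have Riemann coordinates in $\nu\mathbb Z^2$. The \emph{mismatch} of an $i$-front is $m=\tau-\phi_i(w^-,\sigma)$. We call the front \emph{reduced} if $|m|\le\frac34\nu$. A reduced front has $\tau=0$ unless $|\phi_i|\ge\nu/4$. So, by \eqref{hug}, it has $|\tau|\le C|\sigma|^3$ and $|m|\le C\nu^{2/3}|\sigma|$, as Section \ref{sec:prelim} requires.

Three instantaneous operations act on fronts at a common position.
\begin{itemize}
\item \emph{Emission.} If an $i$-front is not reduced, replace $\tau$ by $\tau-\nu\sgn m$ and insert next to it a $j$-front with $\sigma=\nu\sgn m$, $\tau=0$. It goes on the left if $j=1$ and on the right if $j=2$.
\item \emph{Swap.} If a $2$-front is immediately to the left of a $1$-front, exchange them and keep their jumps in $w$.
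\item \emph{Merge.} Replace two adjacent $i$-fronts, at least one a shock, by one front with the sum of the jumps. If the new $\sigma$ is $0$, then so is the new $\tau$, and the front is deleted.
\end{itemize}
Emissions have priority; subject to this, the leftmost available operation is performed. When none is available, the fronts move until two of them meet.

In an \emph{unshifted} approximation every front moves with its nominal speed $s_\alpha$. In a \emph{shifted} one, an $i$-shock may instead follow a Lipschitz curve whose speed differs from $(-1)^i$ by $O(\e)$. In both cases \eqref{eig} shows that fronts which share a position and admit no operation move apart.

Let $L(t)$ be the total strength and $L(t;J)$ the strength located in $J$. Let $E(t)$ be the strength emitted up to time $t$, and $I(t)$ the sum of the products $|\sigma\sigma'|$ over past swaps and merges. Finally, let $\hat w_i(x,t)$ be $w_i(-\infty)$ plus the sum of $\sigma_\alpha$ over the $i$-fronts to the left of $x$.

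\subsection{Control on the BV norm}

\begin{lemma}\label{lem:glimm}
Start from a reduced configuration with states in $Q_\e$ and total strength $L_0\le N$. Then only finitely many operations occur, all states lie in $Q_{2\e}$, and
\[
L\le2L_0,\qquad I\le C_NL_0,\qquad E+\sum|\tau_\alpha|\le C_N\e^2L_0.
\]
\end{lemma}
\begin{proof}
We use induction on the operations, assuming that so far the states lie in $Q_{2\e}$ and $L\le2L_0$. Let $Z=\sum|m_\alpha|$, so that $Z\le C\e^2L_0$ initially. Let $\mathcal Q$ be the sum of $|\sigma_\alpha\sigma_\beta|$ over all pairs, except a $1$-front lying to the left of a $2$-front. By \eqref{hug},
\[
\begin{array}{llll}
\text{swap:}&\Delta Z\le C\e^2|\sigma\sigma'|,&\Delta L=0,&\Delta\mathcal Q=-|\sigma\sigma'|,\\
\text{merge:}&\Delta Z\le C\e|\sigma\sigma'|,&\Delta L\le0,&\Delta\mathcal Q\le-|\sigma\sigma'|,\\
\text{emission:}&\Delta Z\le-\nu/3,&\Delta L=\nu,&\Delta\mathcal Q\le2L_0\nu.
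\end{array}
\]
In particular $I\le L_0^2+2L_0E$.

Let $I_m$ be the part of $I$ due to merges. A merge involving a rarefaction lowers $L$ by $2\nu$, so there are at most $(L_0+E)/2\nu$ of them. Each changes $I_m$ and $\sum\sigma_\alpha^2$ by $O(\e\nu)$. A merge of two shocks raises $\sum\sigma_\alpha^2$ by $2|\sigma\sigma'|$, no other operation lowers this sum, and $\sum\sigma_\alpha^2\le C\e L$. Hence $I_m\le C\e(L_0+E)$, and
\[
Z+E/3\le C\e^2L_0+C\e I_m+C\e^2I\le C\e^2(L_0+E).
\]
So $Z+E\le C\e^2L_0$, and $\sum|\tau_\alpha|\le Z+C\sum|\sigma_\alpha|^3\le C\e^2L_0$.

Swaps and merges create no new value of $\hat w_i$, and an emission moves its values by at most $\nu$. As $|w-\hat w|\le\sum|\tau_\alpha|$, the states stay in $Q_{\e+C\e^2}$. Also $L\le L_0+E$, which closes the induction. Each operation adds at least $\nu^2$ to $I$ or $\nu$ to $E$, so there are finitely many.
\end{proof}

Let $\mathcal A_N$ be the set of compactly supported $\bar u:\R\to Q_\e$ with $\TV(\bar u)\le N$ and $\TV(\bar u;J)\le N(|J|+\sqrt\e)$ for all intervals $J$. Sample $\bar u$ on a fine grid, round toward $0$ to the lattice, and split every jump into fronts with $|\sigma|=\nu$, $\tau=0$. This gives reduced configurations that converge to $\bar u$ in $L^1$ as $\nu\to0$ and obey the same bounds with $2N$.

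All ancestors of an $i$-front travel with speed $(-1)^i+O(\e)$, and the emitted strength is at most $C_N\e^2$. So the resulting approximations, shifted or not, satisfy
\begin{equation}\label{local}
L(t;J)\le C_N(|J|+\sqrt\e)\qquad\text{for all }t\text{ and }J.
\end{equation}
By Helly's theorem a subsequence converges in $L^1$ for every $t$. A limit of unshifted approximations is called a \emph{tracked solution}.

\begin{lemma}[Decay]\label{lem:decay}
Let $\psi$ be a limit, at elapsed time $1$, of shifted approximations with datum in $\mathcal A_N$. Then $\TV(\psi;J)\le4|J|+C_N\e$ for every interval $J$.
\end{lemma}
\begin{proof}
Take $n$ disjoint subintervals $J_l$ of $J$ and consider one approximation. Call a $1$-rarefaction \emph{old} if it was present initially. If $J_l$ contains old rarefactions at time $1$, let $x_l(t)\le x_l'(t)$ be the paths of the first and the last one. Let $D_l(t)$ be the increment of $\hat w_1$ from $x_l(t)-$ to $x_l'(t)-$.

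The increments of $w_1$ over the $J_l$ add up to at most $\sum D_l(1)+n\nu+C\e^2$, since the other rarefactions and the jumps $\tau_\alpha$ have total size $O(\e^2)$. Each $D_l$ changes only through emissions between the two paths, so $\sum|D_l(t)-D_l(1)|\le E$. Rarefactions are not shifted, and $\lambda_1-w_1$ has gradient $O(\e)$. Hence
\[
\dot x_l'-\dot x_l\ge D_l(t)-C\e L(t;[x_l,x_l'])-C\nu.
\]
Summing and integrating gives $\sum D_l(1)\le|J|+C\e+Cn\nu$. Let $\nu\to0$. The positive variation of $w_1(\psi)$ on $J$ is at most $|J|+C\e$, so its total variation is at most $2|J|+C\e$. The same holds for $w_2$.
\end{proof}

\subsection{The $L^1$ estimate for each component}
In the next two proofs we translate one approximation by an arbitrarily small generic amount. By Fubini's theorem, its fronts then meet those of the other only on a null set of times.

\begin{proposition}\label{prop:L1}
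Let $u,v$ be approximations, shifted or not, with data in $\mathcal A_N$, and let $z=u-v$. For $t\le t'$ and $k=1,2$,
\[
\|z_k(t')\|_{L^1}\le\|z_k(t)\|_{L^1}+C_N\sqrt\e\,\|z(t)\|_{L^1}+C_N\mathcal R,\qquad\mathcal R:=\nu^{2/3}+\int\sum_\alpha|\sigma_\alpha||\dot x_\alpha-s_\alpha|\,dt,
\]
where the sum is over the fronts of $u$ and $v$. For tracked solutions the estimate holds with $\mathcal R=0$.
\end{proposition}
\begin{proof}
Write $z=\zeta_1r_1(u,v)+\zeta_2r_2(u,v)$, so that $\zeta_k=z_k+O(\e|z|)$.

\step{Step 1: one front.} Consider an $i$-front $\alpha$ of $u$. The fronts of $v$ are treated by exchanging $u$ and $v$. Put
\begin{gather*}
c_k^\pm=\lambda_k(u^\pm,v)-\dot x_\alpha,\qquad\pi_k^\pm=c_k^\pm\zeta_k^\pm,\qquad|\pi_k|=|\pi_k^+|+|\pi_k^-|,\qquad\vartheta=\nu^{2/3}+|\dot x_\alpha-s_\alpha|,\\
e_\alpha=|\sigma|\big(|\pi_i|+\e|\pi_j|+\vartheta\big),\qquad d_\alpha=(\zeta_i^+\zeta_i^-)_-.
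\end{gather*}
We have $[\pi_1r_1+\pi_2r_2]=[f(u)]-\dot x_\alpha[u]=O(|\sigma|\vartheta)$. By \eqref{eig} and \eqref{RH}, $[r_i]=O(|\sigma|)$ and $[r_j]=O(\e|\sigma|)$. Therefore
\begin{equation}\label{jpi}
|[\pi_1]|+|[\pi_2]|\le Ce_\alpha.
\end{equation}
The numbers $c_j^\pm$ have the same sign and modulus larger than $1$. Since $s_\alpha=\lambda_i(u^\pm,u^\mp)$, \eqref{eig} also gives
\begin{equation}\label{ci}
c_i^\pm=-\big(\tfrac12+O(\e)\big)\zeta_i^\mp+O(\e|\pi_j|+\vartheta),\qquad[\zeta_i]=\sigma(1+O(\e)).
\end{equation}
We claim that
\begin{equation}\label{jabs}
\big[c_j|\zeta_j|\big]\le Ce_\alpha,\qquad\big[c_i|\zeta_i|\big]\le Ce_\alpha-\tfrac12d_\alpha.
\end{equation}
The first bound follows from \eqref{jpi}, and so does the second when $\zeta_i^+\zeta_i^-\ge0$. If $\zeta_i^+\zeta_i^-<0$, then $|\zeta_i^\pm|\le2|\sigma|$. At a shock $\zeta_i^->0>\zeta_i^+$, and \eqref{ci} gives the claim. At a rarefaction the terms $\zeta_i^+\zeta_i^-$ are $O(\nu^2)$, hence at most $Ce_\alpha$.

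Finally, \eqref{ci} implies $\pi_i^\pm\le d_\alpha+C(\e|\pi_j|+\vartheta)$, so
\begin{equation}\label{sign}
|\pi_i|\le-(\pi_i^++\pi_i^-)+C(d_\alpha+\e|\pi_j|+\vartheta).
\end{equation}

\step{Step 2: weights.} Let $S,P,D,H$ be the integrals over $[t,t']$ of the sums, over all fronts, of $|\sigma||\pi_i|$, $|\sigma||\pi_j|$, $d_\alpha$ and $e_\alpha$. Thus $H\le S+\e P+C\mathcal R$. Let $A=\sup_{[t,t']}\|z\|_{L^1}$. If a weight $b$ jumps only at fronts, then between operations
\[
\frac d{dt}\int b|\zeta_k|=\sum_\alpha\big[b\,c_k|\zeta_k|\big]+\int(\partial_tb+\lambda_k\partial_xb)|\zeta_k|,
\]
where the last integral is taken off the fronts. The same formula holds for $(\zeta_k)_\pm$.

With $b=1$, \eqref{jabs} gives
\begin{equation}\label{w1}
\|\zeta_k(t')\|_{L^1}\le\|\zeta_k(t)\|_{L^1}+CH,\qquad A+D\le C\|z(t)\|_{L^1}+CH.
\end{equation}

Next, for $k=1$ let $b$ be the strength of the $2$-fronts to the left of $x$. For $k=2$ let it be the strength of the $1$-fronts to the right. These weights are bounded, and at operations they increase only by the emitted strength. Each front counted in $b$ contributes at most $-\frac12|\sigma||\pi_j|+Ce_\alpha$, and each other front at most $Ce_\alpha$. Hence
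\begin{equation}\label{w2}
P\le C(A+H).
\end{equation}

Last, let $\omega(y)=(1-y)\mathbf 1_{(0,1)}(y)$, and consider $\int b_+(\zeta_i)_++b_-(\zeta_i)_-$ with
\[
b_\pm(x)=\sum_{i\text{-fronts of }u}|\sigma_\alpha|\,\omega\big(\pm(x-x_\alpha)/\sqrt\e\big).
\]
By \eqref{local}, $b_\pm\le C\sqrt\e$, and $|\partial_tb_\pm+\lambda_i\partial_xb_\pm|\le C\e$ off the fronts. Again $b_\pm$ increases at operations only by the emitted strength. Since $2c_i(\zeta_i)_\pm=c_i|\zeta_i|\pm\pi_i$, \eqref{jpi} and \eqref{jabs} give $[c_i(\zeta_i)_\pm]\le Ce_\alpha$ at every front. At an $i$-front of $u$ we have $[b_\pm]=\pm|\sigma|$, which produces the extra term $\frac12|\sigma|(\pi_i^++\pi_i^-)$. Thus
\[
-\int\sum_{i\text{-fronts of }u}|\sigma|(\pi_i^++\pi_i^-)\,dt\le C\sqrt\e\,(A+H).
\]
Combine this with \eqref{sign}, for both families and both solutions, to obtain
\begin{equation}\label{w3}
S\le C\sqrt\e\,(A+H)+C\e(D+P)+C\mathcal R.
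\end{equation}

\step{Step 3: conclusion.} By \eqref{w2} and \eqref{w3}, $H\le C\sqrt\e A+C\e D+C\mathcal R$. With \eqref{w1} this gives $H\le C\sqrt\e\,\|z(t)\|_{L^1}+C\mathcal R$. The first inequality in \eqref{w1} finishes the proof.
\end{proof}

\subsection{A maximum principle for primitives}

\begin{proposition}\label{prop:sup}
Let $u,v$ be tracked solutions with data in $\mathcal A_N$, and $W(x,t)=\int_{-\infty}^x(u-v)$. If $\delta\ge\sqrt\e$ and $t\le t'\le t+\delta$, then
\[
\|W_i(t')\|_{L^\infty}\le\|W_i(t)\|_{L^\infty}+C_N\,\delta\sup_{[t,t']}\|W_j\|_{L^\infty}.
\]
\end{proposition}
\begin{proof}
By symmetry it suffices to bound $W_1$ from above near a point $(x_0,t')$. We work with the approximations, still called $u,v$, and allow errors $O(\nu^{2/3})$.

Delete the fronts that at time $t$ are farther than $3\delta$ from $x_0$. This does not affect the backward cone of speed $2$ from points near $(x_0,t')$. By \eqref{local} and Lemma \ref{lem:glimm}, we now have $L+E+I\le C\delta$. Let $U$ be a continuous piecewise affine function with
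\[
U_x=u,\qquad U_t=-f(u(-\infty))-\sum_{x_\alpha<x}s_\alpha[u]_\alpha=-f(u)+O(\nu^{2/3}),
\]
and define $V$ from $v$ likewise. With suitable additive constants, $U-V$ agrees with $W$ in the cone up to $O(\nu^{2/3})$. So we may take $W=U-V$.

\step{Step 1: a backward characteristic.} Solve $\dot\gamma=\lambda_1(v(\gamma,\cdot))+\nu$ backward from time $t'$. By \eqref{eig}, this speed exceeds the speed of any $1$-front of $v$ on the left side of that front. So $\gamma$ never slides along a front. In forward time it crosses $1$-fronts of $v$ only from left to right, and $2$-fronts only from right to left. For a generic endpoint, $\gamma$ avoids all operation points, does not bend on a front of $u$, and does not run along one.

Consider the strength of the $1$-fronts of $v$ to the right of $\gamma$ plus that of the $2$-fronts to its left. It drops by $|\sigma_\alpha|$ at each crossing and grows only through emissions. So the total strength crossed is at most $C\delta$. Consequently $v$ and $\dot\gamma$ have variation at most $C\delta$ along $\gamma$.

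\step{Step 2: the variation of $\dot W$.} Dots denote derivatives along $\gamma$. The curve may cross a front of $u$ many times, but
\begin{equation}\label{cross}
\sum_{\text{crossings of fronts of }u}|\sigma_\alpha||\dot\gamma-s_\alpha|\le C\delta.
\end{equation}
Indeed, $G=\sum_{x_\alpha<\gamma}|\sigma_\alpha|(\dot\gamma-s_\alpha)$ is $O(\delta)$, and it increases by $|\sigma_\alpha||\dot\gamma-s_\alpha|$ at each crossing. Nominal speeds are Lipschitz functions of the two states. So $G$ changes by $O(|\sigma\sigma'|)$ at a swap or a merge of two shocks, by $O(\nu)$ at the other operations, and by $O(\delta|\Delta\dot\gamma|)$ at a bend of $\gamma$. These changes add up to $O(\delta)$, which proves \eqref{cross}.

The function $\dot U=\dot\gamma u+U_t$ jumps by $\pm(\dot\gamma-s_\alpha)[u]_\alpha$ at a crossing. It jumps by $O(|\sigma\sigma'|)$ at swaps and merges, by $O(\nu)$ at emissions, and by $O(|\Delta\dot\gamma|)$ at bends. So $\TV(\dot U)\le C\delta$. By Step 1, also $\TV(\dot V)\le C\delta$.

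\step{Step 3: integration by parts.} Let $\ell=(1,-\beta(v))$ be the first left eigenvector of $f'(v)$, and let $z=u-v$. Up to $O(\nu^{2/3})$ we have $\dot W=\lambda_1(v)z-f(u)+f(v)$. To that accuracy, \eqref{normal} gives
\[
\ell\cdot\dot W=-\tfrac12z_1^2-\tfrac{\beta_1}2z_2^2+O(\e|z|^2),\qquad|z_2|\le|\dot W_2|+C\e|z_1|.
\]
It follows that $\dot W_1\le g\dot W_2+C\nu^{2/3}$, where $g=\beta(v)+C\dot W_2$. By Steps 1 and 2, $|g|\le C\e$ and $\TV(g)\le C\delta$. Integrating by parts, $\int g\dot W_2\le C\delta\sup_\gamma|W_2|$. Let $\nu\to0$.
\end{proof}

\section{The weight $a$ and the proof of Theorem \ref{reg}}\label{sec:weight}

Let $u$ be an entropy solution. Call $t$ \emph{regular} if it is a Lebesgue point of $t\mapsto u(t)\in L^2_{\rm loc}$. Fix $R$, a regular time $t_0>0$, and a datum in $\mathcal A_N$. Let $\mathcal C_t=\{|x|<R-2(t-t_0)\}$.

Let $\psi^\nu$ be the following shifted approximation starting at time $t_0$. Each shock in the cone follows the curve of Proposition \ref{prop:shift} until it takes part in an operation or leaves the cone. All other fronts move at their nominal speeds.

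\begin{proposition}\label{prop:L2}
If $\e$ is small in terms of $N$, then for regular $t\in(t_0,t_0+1]$,
\[
\|u(t)-\psi^\nu(t)\|^2_{L^2(\mathcal C_t)}+\sqrt\e\int_{t_0}^t\sum_\alpha|\sigma_\alpha||\dot x_\alpha-s_\alpha|^2\le C\|u(t_0)-\psi^\nu(t_0)\|^2_{L^2(\mathcal C_{t_0})}+C_N\nu^{2/3},
\]
where $C$ does not depend on $N$.
\end{proposition}
\begin{proof}
Let $\Theta(x,t)$ be the strength of the $1$-fronts to the right of $x$ plus that of the $2$-fronts to its left. Define
\[
\log a=\tfrac12\big(\beta_1\hat w_1-\beta_2\hat w_2+\sqrt\e\,\Theta\big)-C_1E(t).
\]
The jumps of $a$ across fronts satisfy \eqref{ratio}. Away from the point where they occur, swaps and merges leave $\hat w$ unchanged and do not increase $\Theta$. An emission changes $\hat w$ and $\Theta$ by at most $\nu$. So, for a universal $C_1$, the weight does not increase at operation times. By Lemma \ref{lem:glimm}, $|\log a|\le C_N\sqrt\e\le1$.

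Use the entropy inequality between fronts and Proposition \ref{prop:shift} along them. In the cone we obtain
\[
\partial_t\big(a\,\eta(u|\psi^\nu)\big)+\partial_x\big(a\,q(u;\psi^\nu)\big)\le\sum_\alpha|\sigma_\alpha|\big(C\nu^{2/3}-c\sqrt\e\,|\dot x_\alpha-s_\alpha|^2\big)\delta_{x_\alpha}.
\]
The finitely many operation points are removable, because the vector field is bounded. Integrate over the cone and use $|q(\cdot\,;\cdot)|\le2\eta(\cdot|\cdot)$ on its sides.
\end{proof}

Let $\mathcal D_\ell$ be the set of $\psi:\R\to Q_\e$ with $\TV(\psi;J)\le5|J|/\ell+\sqrt\e$ for all intervals $J$. It is closed in $L^1_{\rm loc}$ and shrinks as $\ell$ grows.

\begin{lemma}\label{lem:step}
There is a universal $C_0$ such that the following holds for every $M\ge2$, once $\e$ is small in terms of $M$. If $0<t_0<t_1$ are regular, $\ell=t_1-t_0$ and $\psi_0\in\mathcal D_{\ell/2M}$, then some $\psi_1\in\mathcal D_\ell$ satisfies
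\[
\|u(t_1)-\psi_1\|_{L^2(-R,R)}\le C_0\|u(t_0)-\psi_0\|_{L^2(-R-4\ell,R+4\ell)}\qquad\text{for all }R>0.
\]
\end{lemma}
\begin{proof}
Rescale so that $\ell=1$. For $n\in\mathbb Z$, the restriction of $\psi_0$ to $[2n-3,2n+3]$, extended by zero, lies in $\mathcal A_N$ with $N=CM$. Apply Proposition \ref{prop:L2} to it, let $\nu\to0$ along a subsequence, and keep the limit at time $t_1$ on $[2n-1,2n+1]$. Join these pieces and truncate both Riemann coordinates to $[-\e,\e]$. Call the result $\psi_1$.

Truncation increases neither the variation nor the distance to $u(t_1)$ in Riemann coordinates. The windows have bounded overlap, so the $L^2$ bound follows. By Lemma \ref{lem:decay}, $\TV(\psi_1;J)\le4|J|+C_N\e(|J|+1)$. Hence $\psi_1\in\mathcal D_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
Fix $M\ge2$ with $M^{1/16}>C_0$. Let $\psi^{(\ell)}(t)$ be obtained by averaging $w(u(t))$ over the cells of a grid of mesh $\ell$. Then $\psi^{(\ell)}(t)\in\mathcal D_\ell$, and its distance to $u(t)$ in $L^8_{\rm loc}$ is controlled by $(\ell^{-1}\int_{|h|\le\ell}\|\Delta_hw(t)\|_{L^8_{\rm loc}}^8\,dh)^{1/8}$.

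By Lemma \ref{lem:besov}, the eighth power of the last quantity has time integral $O(\ell)$ on compact subintervals of $(0,T)$. Multiply by $\ell^{-1/2}$ and sum over dyadic $\ell$. We find that, for almost every $t_0$ and all $R$,
\[
\|u(t_0)-\psi^{(\ell)}(t_0)\|_{L^2(-R,R)}\le C(t_0,R)\,\ell^{1/16}\qquad(0<\ell\le1).
\]

For almost every $t$ we can choose such a regular $t_0<t/2$ so that all the times $t_0+\ell_m$ are regular, where $\ell_m=(t-t_0)M^{-m}$ and $m\ge0$. Start from $\psi^{(\ell_n)}(t_0)$ and apply Lemma \ref{lem:step} successively between the times
\[
t_0,\quad t_0+\ell_n,\quad t_0+\ell_{n-1},\quad\dots,\quad t_0+\ell_0=t.
\]
The function obtained at time $t_0+\ell_m$ lies in $\mathcal D_{\ell_m/2}$, so it is admissible for the next step. We end with an element of $\mathcal D_{t/4}$ whose distance to $u(t)$ in $L^2(-R,R)$ is at most $C(t_0,R+4t)\,C_0^{n+1}\ell_n^{1/16}$. This tends to $0$ as $n\to\infty$. So $u(t)\in\mathcal D_{t/4}$ for almost every $t$, and then for every $t>0$ by weak continuity and Helly's theorem.
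\end{proof}

In particular $u$ is locally Lipschitz from $(0,T)$ to $L^1_{\rm loc}$, and all positive times are regular.

\begin{lemma}\label{lem:ident}
Suppose $t_0>0$, $u(t_0)\mathbf 1_{[-R,R]}\in\mathcal A_N$, and $\e$ is small in terms of $N$. Then, for $t\le t_0+1$, $u(t)$ coincides on $\mathcal C_t$ with a tracked solution having this datum at time $t_0$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:L2}, $\psi^\nu\to u$ in the cone. By the same proposition and the Cauchy--Schwarz inequality, the quantity $\mathcal R$ of $\psi^\nu$ tends to $0$. Proposition \ref{prop:L1} then shows that $\psi^\nu$ and the unshifted approximation with the same initial configuration have the same limits.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

Define $p\in(1,2]$ by $\theta=1/(2p-1)$.

\subsection{A weak $p$-variation norm}
For a bounded function $g$ on an interval $J$, put $\|g\|_{BV}=\sup|g|+\TV(g)$ and
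\[
\|g\|_J^p=\sup_{\lambda>0}\lambda^{p-1}\inf\big\{\|\tilde g\|_{BV}:\ |g-\tilde g|\le\lambda\text{ on }J\big\}.
\]
This quantity is homogeneous, increasing in $J$, and invariant under increasing changes of variable. Directly from the definition,
\begin{gather}
\tfrac12\sup|g|\le\|g\|_J\le\|g\|_{BV},\qquad\|g_1+g_2\|_J^p\le2\|g_1\|_J^p+2\|g_2\|_J^p,\label{n1}\\
\|g\|_{\bigcup J_l}^p\le3\sum_l\|g\|^p_{J_l},\qquad\|bg\|_J^p\le(\sup|b|)^{p-1}\|b\|_{BV}\|g\|_J^p,\label{n2}
\end{gather}
where the $J_l$ are consecutive intervals.

Call $g:\R\to\R$ \emph{admissible} if $g$ is Lipschitz, $g'$ is BV with compact support, and $g(-\infty)=0$. For such $g$ set
\[
\mathcal K(g,\lambda)=\inf\{\TV(\tilde g):\ |g-\tilde g|\le\lambda,\ \tilde g=0\text{ near }-\infty\},\qquad X(g)=\sup_{\lambda>0}\lambda^{p-1}\mathcal K(g,\lambda).
\]
Then $\|g\|_J^p\le2X(g)$ for every $J$, and $X(g)\le\|g\|_J^p$ if $g'$ is supported in $J$. The classical taut string gives almost optimal competitors that are as regular as $g$.

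\begin{lemma}\label{lem:string}
Let $g$ be admissible, $\lambda'>\lambda>0$ and $\xi>0$. There is an admissible $\tilde g$ with $|g-\tilde g|\le\lambda'$, $\TV(\tilde g)\le\mathcal K(g,\lambda)+\xi$, $|\tilde g'|\le\|g'\|_{L^\infty}$, and
\[
\TV(\tilde g';J)\le\TV(g';J)+C\|g'\|_{L^\infty}\qquad\text{for all intervals }J.
\]
\end{lemma}
\begin{proof}
If $\lambda'\ge\sup|g|$, take $\tilde g=0$. Otherwise mollify an almost optimal competitor to get a smooth $g_0$ with $|g_0-g|<\lambda'$. Take $R$ so large that $g'$ is supported in $(-R,R)$, $g_0(-R)=0$ and $\sup|g|\le R\|g'\|_{L^\infty}$. Let $\tilde g$ minimize
\[
\int_{-R}^R\Big(\sqrt{\varrho^2+\tilde g'^2}+\varrho\,\tilde g'^2\Big)
\]
subject to $|\tilde g-g|\le\lambda'$ and $\tilde g(\pm R)=g_0(\pm R)$, and extend it by constants. For small $\varrho$, comparison with $g_0$ gives the bound on $\TV(\tilde g)$.

By the Euler--Lagrange inequality, $\tilde g$ is locally concave where it does not touch $g+\lambda'$, and locally convex where it does not touch $g-\lambda'$. So it is affine off the contact set. At a contact point $x$ with $g-\lambda'$,
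\[
g'(x-)\ge\tilde g'(x-)\ge\tilde g'(x+)\ge g'(x+),
\]
and the reverse inequalities hold at a contact with $g+\lambda'$. If there is a contact point, every slope of $\tilde g$ in $(-R,R)$ is thus a value of $g'$, or lies in one of its jumps, and these values occur in the same order. This gives both bounds on $\tilde g'$. If there is none, $\tilde g$ is affine on $(-R,R)$ with slope at most $\|g'\|_{L^\infty}$ in modulus.
\end{proof}

\subsection{Interpolation}

\begin{proposition}\label{prop:interp}
Let $u,v$ be tracked solutions with data in $\mathcal A_N$, $W=\int_{-\infty}^x(u-v)$, and $X(t)=\max_iX(W_i(t))$. If $\e$ is small in terms of $N$, then $X(t)\le2X(0)$ for $t\le1$.
\end{proposition}
\begin{proof}
Let $\delta$ be small in terms of $N$, and assume $\sqrt\e\le\delta^3$. It suffices to prove
\begin{equation}\label{growth}
X(t')\le(1+C_N\delta^2)X(t)\qquad\text{for }t\le t'\le t+\delta,
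\end{equation}
because $(1+C_N\delta^2)^{1+1/\delta}\le2$ for small $\delta$. By symmetry we estimate only the first component.

Fix $\lambda>0$. We approximate the two components at \emph{different} levels. Lemma \ref{lem:string} gives $g_1,g_2$ with
\begin{align*}
|W_1(t)-g_1|&\le(1+\delta^2)\lambda,&\TV(g_1)&\le(1+\delta^2)X(t)\lambda^{1-p},\\
|W_2(t)-g_2|&\le2\delta\lambda,&\TV(g_2)&\le2X(t)(\delta\lambda)^{1-p}.
\end{align*}
By that lemma and \eqref{local}, the function $v(t)+(g_1',g_2')$ lies in $\mathcal A_{N'}$, with $\e$ replaced by $C\e$. Here $N'$ depends only on $N$. Let $\bar u$ be a tracked solution with this datum at time $t$, and split
\[
W=W^\flat+W^\sharp,\qquad W^\flat=\int_{-\infty}^x(u-\bar u),\qquad W^\sharp=\int_{-\infty}^x(\bar u-v).
\]
Let $b_i=\sup_{[t,t']}\|W_i^\flat\|_{L^\infty}$. Proposition \ref{prop:sup} gives $b_1\le(1+\delta^2)\lambda+C_N\delta b_2$ and $b_2\le2\delta\lambda+C_N\delta b_1$. Hence
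\[
\|W_1^\flat(t')\|_{L^\infty}\le(1+C_N\delta^2)\lambda.
\]
Since $\sqrt\e\,\delta^{1-p}\le\delta^2$, Proposition \ref{prop:L1} gives
\[
\TV(W_1^\sharp(t'))\le\TV(g_1)+C_N\sqrt\e\,\big(\TV(g_1)+\TV(g_2)\big)\le(1+C_N\delta^2)X(t)\lambda^{1-p}.
\]
These two bounds hold for every $\lambda$, and so they imply \eqref{growth}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec:final}
We return to the variables in use before the Lagrangian transformation of Section \ref{sec:normal}. Let $z=u-v$, and let $W$ be the difference of primitives of $u$ and $v$. Let $\kappa\in(0,\frac12)$, to be chosen later, and let $\e$ be small in terms of $\kappa$. \emph{The constants $C$ below do not depend on $\kappa$.}

\step{Step 1: passing from time $\kappa t$ to time $t$.} We claim that for all $x_0$ and $t\in(0,T)$, with $c_0=W(x_0,0)$,
\begin{equation}\label{key}
\|W(t)-c_0\|_{[x_0-t,x_0+t]}\le C\|W(\kappa t)-c_0\|_{[x_0-6t,x_0+6t]}.
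\end{equation}
By translation and scaling, take $x_0=0$, $t=1$ and $U(0,0)=V(0,0)=0$. Let $\tilde W=\tilde U-\tilde V$ be the difference of the transformed primitives. At a fixed time in $[\kappa,1]$, define $y(x)$ and $x'(x)$ by
\[
y=x+\mathbf k\cdot U(x)=x'+\mathbf k\cdot V(x').
\]
Then $\tilde W(y)=U(x)-V(x')$ and $x'-x=\mathbf k\cdot\tilde W(y)$. Therefore
\[
W(x)=(I+B(x))\,\tilde W(y(x)),\qquad B=\bar v\otimes\mathbf k,\qquad\bar v(x)=\int_0^1v\big(x+\xi(x'-x)\big)\,d\xi.
\]
The maps $x\mapsto x+\xi(x'-x)$ are increasing. So Theorem \ref{reg} shows that, on $[-6,6]$, both $B$ and $(I+B)^{-1}-I$ have supremum $O(\e)$ and variation $O(1/\kappa)$. Take $\e^{p-1}\le\kappa$. By \eqref{n1} and \eqref{n2}, $W$ and $\tilde W$ then have comparable norms on corresponding intervals. As $y-x=O(\e)$, it remains to show
\[
\|\tilde W(1)\|_{[-2,2]}\le C\|\tilde W(\kappa)\|_{[-5,5]}.
\]

By Theorem \ref{reg}, the restrictions of $\tilde u(\kappa)$ and $\tilde v(\kappa)$ to $[-5,5]$ lie in $\mathcal A_N$ with $N=C/\kappa$. Lemma \ref{lem:ident} provides tracked solutions that agree with $\tilde u,\tilde v$ in the cone over $[-5,5]$. In that cone, the primitive of their difference is $\tilde W-\tilde W(-5,\kappa)$. The required bound now follows from Proposition \ref{prop:interp} and \eqref{n1}. This proves \eqref{key}.

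\step{Step 2: recursion across scales.} Let $G(t)=W(t)-W(0)$, and define
\[
\Phi(t,R)=t^{1-p}\sum_J\|G(t)\|_J^p,
\]
where $J$ ranges over the intervals $[nt,(n+1)t]$, $n\in\mathbb Z$, that meet $(-R,R)$. Since $W$ is Lipschitz in $(x,t)$, \eqref{n1} gives $\|G(t)\|_J\le Ct$. Thus
\begin{equation}\label{apriori}
\Phi(t,R)\le C(R+t).
\end{equation}
For $J=[nt,(n+1)t]$, let $J^*=[(n-6)t,(n+6)t]$ and $c_J=W(nt,0)$. By \eqref{n1} and H\"older's inequality,
\begin{equation}\label{data}
\|W(0)-c_J\|^p_{J^*}\le Ct^{p-1}\int_{J^*}|z(0)|^p.
\end{equation}
With \eqref{key}, this yields $\|G(t)\|_J^p\le C\|G(\kappa t)\|_{J^*}^p+Ct^{p-1}\int_{J^*}|z(0)|^p$. Cover each $J^*$ by grid intervals of length $\kappa t$, apply \eqref{n2}, and sum over $J$. The $J^*$ have bounded overlap, so
\[
\Phi(t,R)\le C\kappa^{p-1}\Phi(\kappa t,R+7t)+C\int_{-R-7t}^{R+7t}|z(0)|^p.
\]
Now fix $\kappa$ with $C\kappa^{p-1}\le\frac12$; this also fixes $\e$. Iterate the inequality. The remainder tends to zero by \eqref{apriori}, and so $\Phi(t,R)\le C\int_{-R-14t}^{R+14t}|z(0)|^p$. Put $\Psi_J=t^{-p}\|W(t)-c_J\|_J^p$, which is at most $C$. Using \eqref{data} once more,
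\begin{equation}\label{sumPsi}
\sum_Jt\,\Psi_J\le C\int_{-R-14t}^{R+14t}|z(0)|^p.
\end{equation}

\step{Step 3: from primitives to solutions.} By Theorem \ref{reg}, $\|z(t)\|_{BV}\le C$ on each $J$. An integration by parts gives
\[
\int_J|z(t)|^2\le C\sup_J|W(t)-c_J|\le Ct\,\Psi_J^{1/p}.
\]
Next divide $J$ into $m$ equal pieces. The integral of $|z(t)|$ over $J$ is at most $Ct/m$ plus $C$ times the sum of the moduli of the increments of $W(t)$ over the pieces. By the definition of $\|\cdot\|_J$, this sum is at most $t^p\Psi_J\lambda^{1-p}+2m\lambda$ for every $\lambda>0$. Take $\lambda=t/m^2$ and $m\sim\Psi_J^{-\theta}$ (or $m\to\infty$ if $\Psi_J=0$). This gives
\[
\int_J|z(t)|\le Ct\,\Psi_J^{\theta}.
\]
The intervals $J$ have total length at most $C(R+t)$. So H\"older's inequality and \eqref{sumPsi} yield
\[
\|z(t)\|_{L^2(-R,R)}^2\le C(R+t)^{1-1/p}\|z(0)\|_{L^p},\qquad\|z(t)\|_{L^1(-R,R)}\le C(R+t)^{1-\theta}\|z(0)\|_{L^p}^{p\theta},
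\]
with the norms of $z(0)$ taken on $(-R-14t,R+14t)$. Since $p\le2$, the first bound implies \eqref{mainL2}. Since $|z(0)|^p\le C|z(0)|$, the second implies \eqref{mainL1}. \qed

\section{Construction of the shift functions}\label{sec:shift}

We prove Proposition \ref{prop:shift} for $i=1$. We first bound the dissipation when $u$ is a constant or a single shock. We then show that, at small scales along any curve, $u$ is close to such a solution.

\subsection{Pointwise dissipation}
For states $u^\pm\in Q_\e$ and a speed $s$, define
\[
D(u^-,u^+,s)=a_R\big(q(u^+;u_R)-s\eta(u^+|u_R)\big)-a_L\big(q(u^-;u_L)-s\eta(u^-|u_L)\big).
\]

\begin{lemma}\label{lem:point}
If the front is a rarefaction, then $D(u,u,s_*)\le Ca_L\nu^{5/3}$ for all $u\in Q_\e$. If it is a shock, then
\[
D(u^-,u^+,s)\le a_L|\sigma|\big(C\nu^{2/3}-c\sqrt\e\,|s-s_*|^2\big)
\]
whenever $(u^-,u^+)$ is an admissible $1$-shock, or $u^-=u^+$, and $s=\lambda_1(u^-,u^+)$.
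\end{lemma}
\begin{proof}
Moving $u_R$ onto the Hugoniot curve of $u_L$ costs $Ca_L\nu^{2/3}|\sigma|$, so we assume that it lies there. We use three facts. First,
\begin{equation}\label{grad}
\nabla_k\big(q(u;k)-s\eta(u|k)\big)=-\nabla^2\eta(k)\big(f(u)-f(k)-s(u-k)\big).
\end{equation}
Second, $\nabla^2\eta(k)r_1(k)$ is a left eigenvector of $f'(k)$, because $\nabla^2\eta\,f'$ is symmetric. Third, for $s=-1+O(\e)$,
\begin{equation}\label{quad}
q(u;k)-s\eta(u|k)=(u_2-k_2)^2+O(\e|u-k|^2).
\end{equation}

\step{Case 1: rarefaction.} Let $z=u-u_L$. These facts, \eqref{normal} and \eqref{ratio} give
\[
D(u,u,s_*)/a_L=-\tfrac\nu2(z_1^2+\beta_1z_2^2)+\tfrac\nu2(\beta_1-\sqrt\e)z_2^2+O(\e\nu|z|^2+\nu^2)\le C\nu^2.
\]

\step{Case 2: shock.} Parametrize Hugoniot pairs by their midpoints:
\[
u^\mp=y\pm b\,r,\qquad u_{L}=y_0+b_0r_0,\qquad u_R=y_0-b_0r_0.
\]
Here $r=r_1(u^-,u^+)$ and $s$ are smooth functions of $(y,b)$ by the implicit function theorem, and $r_0$ is the value of $r$ at $(y_0,b_0)$. We have $b\ge0$ and $b_0=\frac12|\sigma|(1+O(\e))$. Put $\xi=y-y_0$.

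Let $D_0$ be the value of $D$ when $a_L=a_R=1$, and let $f_*=f(u^\pm)-su^\pm$. Integrating \eqref{grad} along the segment $k=y_0-\vartheta b_0r_0$ gives
\[
D_0=-b^3e(y,b)+b_0G,\qquad G=-\int_{-1}^1r_0\cdot\nabla^2\eta(k)\big(f(k)-sk-f_*\big)\,d\vartheta.
\]
Here $b^3e(y,b)=s[\eta]-[q]$ is the dissipation of $(u^-,u^+)$, and $e$ is smooth.

We expand $G$ to second order in $(y,b,y_0,b_0)$. The linear part of $Y=f(k)-sk-f_*$ does not depend on $\vartheta$. So, to this order, $\nabla^2\eta(k)r_0$ may be replaced in the integral by the left eigenvector $\ell_0=\nabla^2\eta(y_0)r_1(y_0)$. To the same order, $f_*=f(y)-sy+\frac12b^2f''(0)(e_1,e_1)$. Expanding $f$ about $y_0$, and using that $\lambda_1(y_0)-s=-\xi_1$ to first order, we get
\[
\ell_0\cdot Y=\xi_1(\xi_1+\vartheta b_0)+\tfrac12\vartheta^2b_0^2-\tfrac12\xi_1^2-\tfrac{\beta_1}2\xi_2^2-\tfrac12b^2+\text{third order}.
\]
Hence $G=b^2-\frac13b_0^2-\xi_1^2+\beta_1\xi_2^2+G_3$, where $G_3$ is smooth and vanishes to third order at the origin. As $D_0=0$ when $(y,b)=(y_0,b_0)$, it follows that $e(0,0)=\frac23$. Thus
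\[
D_0=-b_0\xi_1^2+\beta_1b_0\xi_2^2-\tfrac13(2b+b_0)(b-b_0)^2+\mathcal E,\qquad\mathcal E=-b^3\big(e-\tfrac23\big)+b_0G_3.
\]

By its definition, $D_0$ vanishes with its gradient in $(y,b)$ at $(y_0,b_0)$. Therefore so does $\mathcal E$. Let $\bar b=\max(b,b_0)$. On the segment from $(y_0,b_0)$ to $(y,b)$,
\[
\mathcal E_{yy}=O(\bar b^3+\e b_0),\qquad\mathcal E_{yb}=O(\bar b^2+\e b_0),\qquad\mathcal E_{bb}=O(\e\bar b).
\]
Since $\bar b\le b_0+|b-b_0|$ and $|\xi|+\bar b\le C\e$, Taylor's formula gives
\[
|\mathcal E|\le C\e\big(b_0|\xi|^2+\bar b\,(b-b_0)^2\big).
\]

Finally, $a_L/a_R=1+(\beta_1+\sqrt\e+O(\e))b_0$. By \eqref{quad},
\[
q(u^-;u_L)-s\eta(u^-|u_L)=\xi_2^2+O\big(\e(|\xi|^2+(b-b_0)^2)\big).
\]
So the terms with $\beta_1$ cancel in $D/a_R$, and for small $\e$,
\[
D/a_R\le-\tfrac12\sqrt\e\,b_0\big(|\xi|^2+(b-b_0)^2\big).
\]
This proves the lemma, because $|s-s_*|\le C(|\xi|+|b-b_0|)$.
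\end{proof}

\subsection{Blow-ups along curves}

\begin{lemma}[cf.\ \cite{AMT,Ta}]\label{lem:liouville}
Let $u$ be an entropy solution with $\mu=0$ on a set $H$. Then $u$ is constant in each of the following cases.
\begin{enumerate}
\item[(i)] $H=\R^2$.
\item[(ii)] $H$ is a half-plane bounded by a line of speed $s\in[-2,2]$. For both families and all rational $k$, the potentials $P_k^\pm$ defined by $dP_k^\pm=\rho_k^\pm(u)\,dx-F_k^\pm(u)\,dt$ are affine on $\partial H$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $Y(R)=\sup_{|h|\le1}R^{-2}\iint_{B_R}|\Delta_hw|^8$. Lemma \ref{lem:besov} and H\"older's inequality give $Y(R)\le CR^{-1}Y(2R)^{7/8}$ for $R\ge1$. Starting from $Y\le C$, three applications yield $Y(R)\le CR^{-169/64}$. So $R^2Y(R)\to0$. Hence $u$ does not depend on $x$, and then not on $t$.

(ii) By reflection and a change of frame, let $H=\{x>0\}$, with fluxes $F_k^\pm-s\rho_k^\pm$. Suppose $w_i$ is not constant, and choose a rational $k$ strictly between its essential infimum and supremum. Then $\rho^\pm=\rho_k^\pm(u)$ are both nontrivial and have disjoint supports. Normalize $\mathbf P=(P_k^+,P_k^-)$ so that $\mathbf P(0,t)=t\mathbf c$.

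We claim that $\mathbf c=0$. If not, take $0\le g\in C_c^\infty(\R^2\setminus\R\mathbf c)$. Since $dP_k^+\wedge dP_k^-=0$, the forms $g(\mathbf P)\,dP_k^\pm$ are closed. So $g(\mathbf P)\rho^\pm$ are nonnegative conserved densities that move with bounded speed and vanish near $\partial H$. They also vanish for all $t$ in a half-line, because $P_k^\pm(x,t)\ge tc^\pm$. By finite speed of propagation they vanish identically.

Thus $\nabla\mathbf P=0$ almost everywhere on $\{\mathbf P\notin\R\mathbf c\}$. The Lipschitz function $c^-P_k^+-c^+P_k^-$ therefore has zero gradient almost everywhere. This means $c^-\rho^+=c^+\rho^-$, which is impossible. So $\mathbf c=0$.

Now suppose that one of the two densities has relative speed everywhere $\ge\xi$, or everywhere $\le-\xi$, for some $\xi>0$. Its potential $P$ then satisfies $P_t+\xi P_x\le0$, or $P_t-\xi P_x\ge0$. Since $P=0$ on $\partial H$, we get $P\le0$. But $P_x\ge0$, so $P\equiv0$, a contradiction.

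This applies to a family $i$ with $|(-1)^i-s|\ge1$, so the corresponding coordinate is constant. For the other family $\lambda_i|_{w_i=k}$ is then a constant, and we may choose $k$ so that it differs from $s$. By Lemma \ref{lem:cut}, the same argument applies to $\rho^+$ or to $\rho^-$.
\end{proof}

Let $\mathcal J$ be the set of entropy solutions on $\R^2$, with values in $Q_\e$, that are constant on each side of some line. Its elements are constants and admissible shocks.

\begin{lemma}\label{lem:blow}
Let $h_n\to h$ uniformly on $[t_0,t_1]$, with $|\dot h_n|\le2$, and let $\Delta_n\to0$. Let $B^n(t)$ be the square of half-side $6\Delta_n$ centered at $(h_n(t),t)$, and put
\[
d_n(t)=\Delta_n^{-2}\inf_{\bar u\in\mathcal J}\|u-\bar u\|_{L^1(B^n(t))}.
\]
Then $\int_{t_0}^{t_1}d_n\,dt\to0$.
\end{lemma}
\begin{proof}
The $d_n$ are uniformly bounded. So it suffices to find, within any subsequence, a further one along which $d_n\to0$ almost everywhere.

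Let $\Gamma$ be the graph of $h$, and let $RB^n(t)$ be the concentric dilate of $B^n(t)$. By Fubini's theorem, $\int\Delta_n^{-1}\mu(RB^n(t)\setminus\Gamma)\,dt$ is at most $CR$ times the $\mu$-measure of a shrinking neighborhood of $\Gamma$ with $\Gamma$ removed. It therefore tends to $0$. After extraction, $\Delta_n^{-1}\mu(RB^n(t)\setminus\Gamma)\to0$ for almost every $t$ and every $R$.

Let $(\rho,F)$ be a $C^2$ entropy pair with production $m$. Smoothing the indicator of $\{x>h(t)\}$ and passing to a weak limit gives
\[
\partial_t\big(\rho\mathbf 1_{\{x>h\}}\big)+\partial_x\big(F\mathbf 1_{\{x>h\}}\big)=m\mathbf 1_{\{x>h\}}+b(t)\delta_h
\]
for some $b\in L^\infty$. The same holds on the other side of $\Gamma$. Fix a time $t$ as above at which $h$ is differentiable, and which is a Lebesgue point of the functions $b$ for the countably many pairs in Lemma \ref{lem:liouville}(ii).

Rescale $u$ about $(h_n(t),t)$ by $\Delta_n$. By Lemma \ref{lem:besov}, any subsequence has a further one converging in $L^1_{\rm loc}$. We may assume that the rescaled curve $\Gamma$ either goes to infinity or converges to a line. In the first case the limit is constant by Lemma \ref{lem:liouville}(i). In the second case it has no dissipation off the line and constant normal traces on each side, so it belongs to $\mathcal J$ by Lemma \ref{lem:liouville}(ii). Hence $d_n(t)\to0$.
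\end{proof}

\subsection{Proof of Proposition \ref{prop:shift}}
Let $h$ be any Lipschitz curve. In the definition of $(\eta^h,q^h)$, replace the step function of $x-h(t)$ by smooth increasing approximations and use the two relative entropy inequalities. In the limit,
\begin{equation}\label{crude}
\partial_t\eta^h+\partial_xq^h\le\Big(\sup_{k\in Q_\e}D(k,k,\dot h)\Big)\delta_h.
\end{equation}
With Lemma \ref{lem:point}, this settles the case of a rarefaction.

For a shock, normalize $a_L=1$. Let $\mathcal M_h[u]$ be the left side minus the right side of the inequality in Proposition \ref{prop:shift}. By \eqref{crude}, $\mathcal M_h[u]\le C\delta_h$ whenever $|\dot h|\le2$.

\step{Step 1: approximate shifts.} Divide $[t_0,t_1]$ by points $t^l$ into $n$ steps of length $\Delta$. Suppose $h_n$ has been defined up to time $t^l$, starting from $h_n(t_0)=x_0$. On the box
\[
\Omega_l=\{|x-h_n(t^l)|<3\Delta,\ t^l<t<t^{l+1}\},
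\]
choose $\bar u_l\in\mathcal J$ that minimizes the $L^1$ distance to $u$ up to an error $\Delta^3$. Continue $h_n$ as a $1$-characteristic of $\bar u_l$: it moves with speed $\lambda_1(\bar u_l)$ off the jump, crosses a $2$-shock, and follows a $1$-shock after meeting it. Then $|\dot h_n+1|\le C\e$. By Lemma \ref{lem:point}, $\mathcal M_{h_n}[\bar u_l]\le0$ in $\Omega_l$. Pass to a subsequence along which $h_n\to h$ uniformly.

\step{Step 2: the limit.} Fix a test function $\varphi\ge0$ and a small $\xi>0$. Choose $\chi_l\in C_c^\infty(\Omega_l;[0,1])$ with $|\nabla\chi_l|\le C/(\xi\Delta)$, equal to $1$ on the graph of $h_n$ for $t^l+\xi\Delta\le t\le t^{l+1}-\xi\Delta$. Let $\varphi_l=\inf_{\Omega_l}\varphi$.

The function $\varphi-\sum\varphi_l\chi_l$ is nonnegative, and its integral against $\delta_{h_n}$ is at most $C_\varphi(\xi+\Delta)$. Moreover,
\[
\langle\mathcal M_{h_n}[u],\chi_l\rangle\le\langle\mathcal M_{h_n}[u]-\mathcal M_{h_n}[\bar u_l],\chi_l\rangle\le\frac C{\xi\Delta}\|u-\bar u_l\|_{L^1(\Omega_l)}.
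\]
Since $\Omega_l\subset B^n(t)$ for $t\in[t^l,t^{l+1}]$, we conclude that
\[
\langle\mathcal M_{h_n}[u],\varphi\rangle\le C_\varphi(\xi+\Delta)+\frac{C_\varphi}\xi\Big(\Delta+\int d_n\,dt\Big).
\]
Let $n\to\infty$, using Lemma \ref{lem:blow}, and then let $\xi\to0$. The pairs $(\eta^{h_n},q^{h_n})$ converge in $L^1_{\rm loc}$, and $\int\varphi(h_n,t)|\dot h_n-s_*|^2\,dt$ is lower semicontinuous. Therefore $\mathcal M_h[u]\le0$. \qed

\end{document}
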